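\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Ricci flow on non-negatively curved four-manifolds]{Ricci flow on non-collapsed four-manifolds with non-negative sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete non-compact four-manifold with non-negative sectional curvature, whose unit balls have volume bounded from below, is the initial value of a complete Ricci flow with curvature at most $\alpha/t$. No upper bound on the initial curvature is assumed, and no lower bound on any curvature condition that the flow preserves. If the manifold is not diffeomorphic to $\R^4$, a complete flow exists without the volume assumption.

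The proof couples the Ricci flow with the heat flow of Thorpe's four-form. The loss of non-negative sectional curvature is then quadratic in this form, and the $L^2$ norm of the form is controlled by the Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Short-time existence with unbounded curvature}
The first question about the Ricci flow $\partial_tg=-2\Ric(g)$ on a non-compact manifold is whether it can be started. Shi \cite{Shi} showed that it can if the initial metric is complete with bounded curvature. On surfaces no assumption is needed, by Giesen-Topping \cite{GT}. In higher dimensions some assumption is needed, see \cite{NoFlow}.

The natural substitute for a curvature bound is a sign. Cabezas-Rivas and Wilking \cite{CRW} constructed a complete flow from every open manifold with non-negative complex sectional curvature. In dimensions $n\le3$ this is the same as $\sec\ge0$. For non-collapsed manifolds, that is, those with $\inf_x\Vol(B(x,1))>0$, much more is known. A lower bound on the Ricci curvature suffices in dimension three, by the work of Simon \cite{Simon}, Hochard \cite{Hochard} and Simon-Topping \cite{ST}. In all dimensions, a lower bound on the curvature operator, the complex sectional curvature or the $1$-isotropic curvature suffices, by Bamler, Cabezas-Rivas and Wilking \cite{BCRW} and Lai \cite{Lai}. Lee \cite{LeeKato} allowed a Kato-type lower bound on the last of these, and an invariant cone special to dimension four is treated in \cite{DHP}. Another group of results assumes that the full curvature tensor is locally small in $L^{n/2}$, see \cite{CHL,Martens,LeeLee}.

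Each of these theorems rests on a smallness assumption or on a cone of curvature operators that the flow preserves. The classical condition $\sec\ge0$ is not preserved when $n\ge4$, as shown by Ni \cite{Ni} and Bettiol-Krishnan \cite{BK}. To our knowledge it has remained open in dimension four whether a complete manifold with $\sec\ge0$ admits a Ricci flow, even if it is non-collapsed. We settle the non-collapsed problem.

\begin{thm}\label{thm:main}
For any $v>0$ there is $\alpha(v)>0$ with the following property. Let $(M^4,g_0)$ be complete and non-compact, with
\[
\sec(g_0)\ge0\qquad\text{and}\qquad \Vol_{g_0}(B_{g_0}(x,1))\ge v\quad\text{for all }x\in M.
\]
Then for any $\delta>0$ there are $T=T(g_0,\delta)>0$ and a smooth complete Ricci flow $g(t)$ on $M\times[0,T]$ with $g(0)=g_0$, such that for $t\in(0,T]$,
\begin{enumerate}
\item[(i)] $|\Rm(g(t))|\le\alpha t^{-1}$ and $\mathrm{inj}(g(t))\ge\sqrt{t/\alpha}$;
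\item[(ii)] $\Rm(g(t))\ge-\delta t^{-1}$;
\item[(iii)] $\sec(g(t))\ge-m(t)$, where $m\ge0$ and $\int_0^Tm(t)\,dt\le\delta$.
\end{enumerate}
\end{thm}

By Lee's uniqueness theorem \cite{LeeUnique}, this is the only complete flow from $g_0$ with a bound of the form $|\Rm|\le C/t$. Theorem \ref{thm:main} applies to metrics whose isotropic curvature is unbounded from below, so that none of the pointwise conditions in \cite{CRW,BCRW,Lai} holds; see Appendix \ref{app:example}. Combining it with the structure of souls, we can drop the volume assumption for every topological type but one.

\begin{thm}\label{thm:soul}
Let $(M^4,g_0)$ be complete and non-compact with $\sec(g_0)\ge0$. If $M$ is not diffeomorphic to $\R^4$, then there is a smooth complete Ricci flow on $M\times[0,T]$ starting from $g_0$, for some $T>0$.
\end{thm}

We do not treat collapsed metrics on $\R^4$. These exist (see \cite[Corollary 3 and Theorem 4]{CRW}), and for them the question stays open. We also do not bound $T$ from below in terms of $v$ alone, and we make no claim in dimensions $n\ge5$.

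\medskip

\textit{Sketch of Theorem \ref{thm:main}:}
In dimension four, $\sec\ge0$ holds if and only if $\Rm+\omega\ge0$ for some four-form $\omega$, by a result of Thorpe \cite{Thorpe}. We show that $|\omega|^2$ is bounded pointwise by the Gauss-Bonnet integrand. The integral of the latter is finite, so $\omega$ is small in $L^2$ near infinity. This norm is scaling invariant, and the part of $\omega$ on a compact set can be scaled away. Next we let $\omega$ evolve by the heat equation along the Ricci flow, and find that $\Rm+\omega\ge0$ is preserved up to an error of order $|\omega|^2$. This error is integrable in time. Hence distances cannot expand much, volume cannot collapse, and the curvature is at most $\alpha/t$. We prove these estimates on closed manifolds, and apply them to doubles of large convex subsets of $M$.

\subsection{Almost preservation of a lower sectional curvature bound}
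The two ingredients can be stated separately. The first is static. We write $\Rm_-$ for the negative part of the lowest eigenvalue of the curvature operator.

\begin{thm}\label{thm:L2}
If $(M^4,g)$ is complete with $\sec(g)\ge0$, then
\[
\int_M(\Rm_-)^2\,\dvol_g\le\frac{4\pi^2}{3}\chi(M).
\]
\end{thm}

The pointwise inequality behind it is a quantitative form of Milnor's observation that the Gauss-Bonnet integrand is non-negative when $\sec\ge0$, see \cite{Chern}. Thorpe's form has been used to estimate this integrand under positive curvature bounds in \cite{BKM,Euler}. The second ingredient is a uniform estimate for the flow.

\begin{thm}\label{thm:closed}
For any $v>0$ there is $\alpha(v)>0$, and for any $\delta>0$ there is $\e(v,\delta)\in(0,1)$, such that the following holds. Let $(N^4,g_0)$ be closed and let $\omega_0$ be a smooth four-form on $N$ with
\begin{enumerate}
\item[(a)] $\Vol_{g_0}(B_{g_0}(x,1))\ge v$ for all $x\in N$;
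\item[(b)] $\Rm(g_0)+\omega_0\ge-1$;
\item[(c)] $\|\omega_0\|_{L^2(g_0)}\le\e$.
\end{enumerate}
Then the Ricci flow from $g_0$ exists on $[0,\e^2]$. For $x\in N$ and $t\in(0,\e^2]$ it satisfies
\begin{equation}\label{eq:bounds}
|\Rm(g(t))|\le\alpha t^{-1},\qquad \Vol_{g(t)}\big(B_{g(t)}(x,\sqrt t)\big)\ge\alpha^{-1}t^2,
\end{equation}
as well as (ii) and (iii) of Theorem \ref{thm:main} with $T=\e^2$.
\end{thm}

The case $\omega_0=0$ is contained in \cite[Theorem 1]{BCRW}. We use the heat kernel estimate of that paper and follow its continuity scheme. To estimate the quadratic term we cut Duhamel's integral at time $t/2$ and use a scaling invariant integral bound on the first half. This is done for the Ricci-DeTurck flow by Koch-Lamm \cite{KL}, and for backgrounds with curvature at most $\alpha/t$ by Chan-Lai-Lee \cite[Section 4]{CLL}. The use of a time-integrable lower curvature bound to prevent collapse appears in \cite{LeeKato}, and the doubling construction is adapted from \cite{CRW}. The new points are the coupled equation in Lemma \ref{lma:evolution} and its combination with the $L^2$ bound.

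\section{Preliminaries: curvature in dimension four}

Manifolds are connected and need not be orientable. We regard $\Rm$ as a symmetric operator on $\Lambda^2TM$, equal to the identity on the unit sphere, so that the scalar curvature is $R=2\tr\Rm$. A real number also stands for that multiple of the identity.

A four-form $\omega$ defines a symmetric operator on $\Lambda^2TM$ by $\langle\omega\xi,\zeta\rangle=\omega(\xi\wedge\zeta)$. After a local choice of orientation, $\omega=w\,\dvol$ acts as $w*$, where $*$ is the Hodge star and $|w|=|\omega|$. Since $\xi\wedge\xi=0$ for a simple bivector, $\Rm+\omega\ge-k$ implies $\sec\ge-k$. Conversely, Thorpe \cite{Thorpe} (see also \cite{BKM}) proved:
\begin{equation}\label{eq:thorpe}
\text{if $\sec\ge0$ at a point, then $\Rm+w*\ge0$ there for some $w\in\R$.}
\end{equation}

Let $E:=\tr(\Rm*\Rm\,*)$, which does not depend on the orientation. The Gauss-Bonnet-Chern formula for a closed manifold reads $\int E\,\dvol=8\pi^2\chi$. For a complete non-compact oriented four-manifold with $\sec\ge0$, Poor \cite{Poor} and Walter \cite{Walter} proved the Cohn-Vossen inequality
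\begin{equation}\label{eq:CV}
\int_ME\,\dvol\le8\pi^2\chi(M)<\infty.
\end{equation}
The non-orientable case follows by passing to the double cover.

\begin{lma}\label{lma:euler}
If $\Rm+w*\ge0$ at a point, then $6w^2\le E$ at that point.
\end{lma}

\begin{proof}
Let $S=\Rm+w*$ and $W=S^{1/2}*S^{1/2}$. The first Bianchi identity says that $\tr(\Rm\,*)=0$. Since $*^2=1$ on a six-dimensional space,
\[
\tr W=\tr(S*)=6w,\qquad \tr W^2=\tr(S*S*)=E+6w^2.
\]
As $*$ has signature $(3,3)$, the symmetric operator $W$ has at most three positive and at most three negative eigenvalues. Apply the Cauchy-Schwarz inequality to those eigenvalues that have the sign of $w$. This gives $36w^2\le3\tr W^2=3E+18w^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
By \eqref{eq:thorpe} and Lemma \ref{lma:euler}, we have $(\Rm_-)^2\le w^2\le E/6$ at every point. Now integrate.
\end{proof}

\begin{prop}\label{prop:form}
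Let $(M^4,g)$ be complete with $\sec\ge0$. For any $\e>0$ there are $\Lambda\ge1$ and a smooth four-form $\omega$ on $M$ with $\Rm+\omega\ge-\Lambda$ and $\|\omega\|_{L^2}\le\e$.
\end{prop}

\begin{proof}
Fix a continuous integrable function $\eta>0$ on $M$. By \eqref{eq:thorpe}, Lemma \ref{lma:euler} and continuity, every point has a neighborhood carrying a smooth four-form $\omega'$ with
\[
\Rm+\omega'\ge-1,\qquad |\omega'|^2\le E/6+\eta.
\]
Both conditions are convex in $\omega'$, so a partition of unity gives such a form on all of $M$. It lies in $L^2$ by \eqref{eq:CV}. Choose a compactly supported cut-off function $\psi$ so that $\omega:=(1-\psi)\omega'$ has $L^2$ norm at most $\e$, and put $\Lambda=1+\sup|\psi\omega'|$.
\end{proof}

If $(g,\omega)$ is replaced by $(\lambda g,\lambda\omega)$, then the operator $\Rm+\omega$ is divided by $\lambda$, while $\|\omega\|_{L^2}$ is unchanged.

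\section{Ricci flow coupled with a four-form}

This section contains the proof of Theorem \ref{thm:closed}. Throughout, $g(t)$ is a smooth Ricci flow on a closed four-manifold $N$ for $t\in[0,\tau]$, and $\omega(t)$ is the solution of
\[
\partial_t\omega=\Delta_{g(t)}\omega,\qquad\omega(0)=\omega_0.
\]
Locally $\omega=w\,\dvol_{g(t)}$. Because $\partial_t\dvol=-R\,\dvol$, we have
\begin{equation}\label{eq:w}
(\partial_t-\Delta)w=Rw.
\end{equation}
Let $\ell\ge0$ be the negative part of the lowest eigenvalue of $\Rm+\omega$. Thus
\begin{equation}\label{eq:lower}
\sec\ge-\ell,\qquad\Rm\ge-\ell-|\omega|.
\end{equation}

\subsection{The coupled evolution equation}
The potential $Rw$ in \eqref{eq:w} is exactly the one that removes all terms linear in $\omega$ from the equation for $\ell$.

\begin{lma}\label{lma:evolution}
In the barrier sense,
\[
(\partial_t-\Delta)\ell\le R\ell+12\ell^2+12|\omega|^2.
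\]
\end{lma}

\begin{proof}
Where $\ell=0$, the zero function is a barrier. So we work at a point where $\ell>0$.

Let $D_t$ be the time derivative that is compatible with the evolving metric. Then $(D_t-\Delta)\Rm=2Q(\Rm)$, where $Q(S)=S^2+S^\#$. We use two facts from \cite{Ham86}, both valid for every symmetric operator $S$ on $\Lambda^2\R^4$. First, $S\ge0$ implies $S^\#\ge0$. Second, with respect to $\Lambda^2=\Lambda^+\oplus\Lambda^-$,
\[
Q\begin{pmatrix}A&B\\B^T&C\end{pmatrix}
=\begin{pmatrix}A^2+BB^T+2A^\#&AB+BC+2B^\#\\ (AB+BC+2B^\#)^T&C^2+B^TB+2C^\#\end{pmatrix},
\]
where $\#$ on the right denotes the cofactor matrix, in suitably oriented bases.

Let $A,B,C$ be the blocks of $\Rm$, so that $\tr A=\tr C=R/4$. The operator $S:=\Rm+\omega+\ell$ is non-negative and has a unit null vector $\xi$. Its blocks are $A+a$, $B$ and $C+c$, where $a=\ell+w$ and $c=\ell-w$. We have
\[
(A+a)^\#=A^\#+a(\tr A-A)+a^2.
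\]
Hence the diagonal blocks of $Q(S)-Q(\Rm)$ are $\frac12Ra+3a^2$ and $\frac12Rc+3c^2$, and the off-diagonal block is $(a+c)B=2\ell B$. Writing $\mathcal B$ for the off-diagonal part of $\Rm$, this says
\[
2Q(S)=2Q(\Rm)+R(\ell+\omega)+6(\ell+\omega)^2+4\ell\mathcal B.
\]
The operator $*$ is parallel for $\nabla$ and $D_t$, so \eqref{eq:w} gives $(D_t-\Delta)\omega=R\omega$ as operators. Therefore
\begin{equation}\label{eq:identity}
(D_t-\Delta)(\Rm+\omega)=2Q(S)-R\ell-6(\ell+\omega)^2-4\ell\mathcal B.
\end{equation}
We have $Q(S)\ge0$, and
\[
2\langle\mathcal B\xi,\xi\rangle=\langle S\xi,\xi\rangle-\langle S{*\xi},{*\xi}\rangle\le0.
\]
Extend $\xi$ to a local unit section with $\nabla\xi=\Delta\xi=D_t\xi=0$ at the given point. The smooth function $\varphi=-\langle(\Rm+\omega)\xi,\xi\rangle$ touches $\ell$ from below there. By \eqref{eq:identity}, at that point
\[
(\partial_t-\Delta)\varphi\le R\ell+6(\ell+|\omega|)^2\le R\ell+12\ell^2+12|\omega|^2.\qedhere
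\]
\end{proof}

\subsection{Mapping properties of the heat kernel}\label{subsec:kernel}
In this subsection and the next, we assume that $\tau\le1$, that $\sec(g(0))\ge-1$, and that \eqref{eq:bounds} holds on $(0,\tau]$ for some $\alpha\ge1$. The letter $K$ denotes constants depending only on $\alpha$, which may change from line to line.

Let $P_{s,t}f$ be the value at time $t$ of the solution of $(\partial_t-\Delta-R)u=0$ with $u(s)=f$, and let $G(x,t;y,s)>0$ be its kernel. The norm $\|\cdot\|_p$ of a function at time $t$ is taken with respect to $\dvol_{g(t)}$. Under \eqref{eq:bounds}, the estimate of \cite[Proposition 3.1]{BCRW} gives
\begin{equation}\label{eq:gauss}
G(x,t;y,s)\le Kt^{-2}\exp\left(-\frac{d_{g(s)}(x,y)^2}{Kt}\right)\qquad\text{for }0\le s\le t/2.
\end{equation}
The curvature bound in \eqref{eq:bounds} and \cite[Lemma 8.3(b)]{Per} give
\begin{equation}\label{eq:shrink}
d_{g(t)}\ge d_{g(0)}-K\sqrt t.
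\end{equation}

\begin{lma}\label{lma:kernel}
The following estimates hold for $t\in(0,\tau]$.
\begin{enumerate}
\item[(a)] $\|P_{s,t}f\|_\infty\le K\|f\|_\infty$ for $0\le s\le t$.
\item[(b)] $\|P_{s,t}f\|_q\le Kt^{-2(1/p-1/q)}\|f\|_p$ for $0\le s\le t/2$ and $1\le p\le q\le\infty$.
\item[(c)] $\int_0^\tau s^{1-4/q}\,\|P_{0,s}f\|_q^2\,ds\le K\|f\|_2^2$ for $q=3$ and $q=\infty$.
\end{enumerate}
\end{lma}

\begin{proof}
For $s\ge t/2$, assertion (a) follows from the maximum principle, since $R\le K/t$ on $[t/2,t]$. Let $s\le t/2$. The bound $R\ge-12$ is preserved by the flow, so $\dvol_{g(s)}\le e^{12}\dvol_{g(0)}$. By \eqref{eq:gauss}, \eqref{eq:shrink} and volume comparison for $g(0)$,
\[
\int_NG(x,t;y,s)\,\dvol_{g(s)}(y)\le Kt^{-2}\int_N\exp\left(-\frac{d_{g(0)}(x,y)^2}{Kt}\right)\dvol_{g(0)}(y)\le K.
\]
This proves (a).

The integral $\int_Nu\,\dvol_{g(t)}$ is constant for solutions of $(\partial_t-\Delta-R)u=0$, so (b) holds for $p=q=1$. It holds for $p=q=\infty$ by (a), and for $(p,q)=(1,\infty)$ by \eqref{eq:gauss}. The other cases follow from the Riesz-Thorin theorem.

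For (c) we use an interpolation argument known from semilinear heat equations, see \cite{Giga}. Consider the sublinear map
\[
(\mathcal Tf)(s):=s^{-2/q}\|P_{0,s}f\|_q,
\]
and give $(0,\tau]$ the measure $d\mu=s\,ds$. For $p=1$ and $p=3$, assertion (b) shows that $(\mathcal Tf)(s)\le Ks^{-2/p}\|f\|_p$. Hence
\[
\mu\{\mathcal Tf>\lambda\}\le\tfrac12\big(K\|f\|_p/\lambda\big)^p\qquad\text{for all }\lambda>0.
\]
So $\mathcal T$ is of weak type $(1,1)$ and $(3,3)$. By the Marcinkiewicz theorem it is bounded from $L^2(g(0))$ to $L^2(\mu)$, which is (c).
\end{proof}

\subsection{An integrable lower bound for the sectional curvature}

\begin{prop}\label{prop:apriori}
In the setting of Subsection \ref{subsec:kernel}, assume that $\ell(\cdot,0)\le1$ and $\|\omega_0\|_2\le\e$, and let $m(t)=\max_N\ell(\cdot,t)$. If $\tau+\e^2$ is sufficiently small in terms of $\alpha$, then for $t\in(0,\tau]$,
\[
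t\|\omega(t)\|_\infty\le K\e,\qquad t\,m(t)+\int_0^\tau m(s)\,ds\le K(\tau+\e^2).
\]
\end{prop}

\begin{proof}
By \eqref{eq:w} and the maximum principle, applied on the orientation cover if necessary, $|\omega(t)|\le P_{0,t}|\omega_0|$. Put $a_q(s)=\|\omega(s)\|_q$. Lemma \ref{lma:kernel}(b) and (c) give
\begin{gather}
a_3(s)\le K\e s^{-1/3},\qquad a_\infty(s)\le K\e s^{-1},\label{eq:a-point}\\
\int_0^\tau\big(s^{-1/3}a_3(s)^2+s\,a_\infty(s)^2\big)\,ds\le K\e^2.\label{eq:a-int}
\end{gather}
This includes the first assertion.

Let $I(t)=\int_0^tm$. By Lemma \ref{lma:evolution}, the function $u=e^{-12I}\ell$ satisfies $(\partial_t-\Delta-R)u\le12|\omega|^2$ in the barrier sense, and $u(\cdot,0)\le1$. The maximum principle yields
\[
u(t)\le P_{0,t}1+12\int_0^tP_{s,t}\big(|\omega(s)|^2\big)\,ds.
\]
For $s\le t/2$ we use Lemma \ref{lma:kernel}(b) with $(p,q)=(3/2,\infty)$, and for $s\ge t/2$ we use Lemma \ref{lma:kernel}(a). We obtain $m\le e^{12I}F$, where
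\[
F(t):=K+Kt^{-4/3}\int_0^{t/2}a_3(s)^2\,ds+K\int_{t/2}^ta_\infty(s)^2\,ds.
\]
By \eqref{eq:a-point}, $tF(t)\le K(\tau+\e^2)$. By Fubini's theorem and \eqref{eq:a-int},
\[
\int_0^\tau F\,dt\le K\tau+K\int_0^\tau\big(s^{-1/3}a_3(s)^2+s\,a_\infty(s)^2\big)\,ds\le K(\tau+\e^2).
\]
We may therefore assume that $\int_0^\tau F\le1/24$. Since $(e^{-12I})'=-12me^{-12I}\ge-12F$, it follows that $e^{-12I}\ge1/2$ on $[0,\tau]$. Hence $m\le2F$, which gives the second assertion.
\end{proof}

\subsection{Uniform existence on closed manifolds}
We need the following case of \cite[Corollary 11.6(a)]{Per}, obtained by letting the radius there tend to infinity.

\begin{lma}\label{lma:perelman}
For any $v'>0$ there is $B(v')$ such that the following holds. Let $g(t)$, $t\in(0,1]$, be a complete four-dimensional Ricci flow with $\Rm\ge0$ and with bounded curvature on compact time intervals. If every ball of radius $r$, for every $r>0$ and at every time, has volume at least $v'r^4$, then $|\Rm(g(t))|\le B/t$.
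\end{lma}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
By (b), $\sec(g_0)\ge-1$. By (a) and volume comparison there is $v'(v)>0$ with
\begin{equation}\label{eq:initialvol}
\Vol_{g_0}(B_{g_0}(x,r))\ge v'r^4\qquad\text{for all }x\in N,\ r\in(0,1].
\end{equation}
We set $\alpha=\max\{1,2B(v'),2/v'\}$. It suffices to show that for small $\e$ the flow exists and satisfies \eqref{eq:bounds} on $(0,\e^2]$. Indeed, (ii) and (iii) then follow from \eqref{eq:lower} and Proposition \ref{prop:apriori}, after decreasing $\e$ in terms of $\delta$.

Suppose that this fails for a sequence $(N_i,g_i(0),\omega_i(0))$ with $\e_i\to0$. Both inequalities in \eqref{eq:bounds} are strict for small $t>0$, and the flow can be continued as long as its curvature is bounded. So there are $t_i\in(0,\e_i^2)$ and $x_i\in N_i$ such that \eqref{eq:bounds} holds on $(0,t_i]$, with equality in one of the two inequalities at $(x_i,t_i)$.

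Let $\hat g_i(t)=t_i^{-1}g_i(t_it)$ for $t\in[0,1]$. We apply Proposition \ref{prop:apriori} with $\tau=t_i$. Together with \eqref{eq:lower} and $\partial_tg=-2\Ric\le6m(t)g$, it gives $\delta_i\to0$ such that for $t\in(0,1]$,
\begin{equation}\label{eq:rescaled}
\Rm(\hat g_i(t))\ge-\delta_i/t,\qquad \hat g_i(t)\le e^{\delta_i}\hat g_i(0),\qquad\sec(\hat g_i(0))\ge-\delta_i.
\end{equation}
By \eqref{eq:bounds}, the injectivity radius estimate of \cite{CGT} and Hamilton's compactness theorem \cite{Ham95}, a subsequence of $(N_i,\hat g_i(t),x_i)$ converges smoothly to a complete flow $(N_\infty,g_\infty(t),x_\infty)$, $t\in(0,1]$. The limit satisfies $\Rm\ge0$ and $|\Rm|\le\alpha/t$.

\begin{claim}\label{claim:avr}
For each $t\in(0,1]$, the asymptotic volume ratio of $g_\infty(t)$ satisfies
\[
\lim_{L\to\infty}L^{-4}\,\Vol_{g_\infty(t)}\big(B_{g_\infty(t)}(x_\infty,L)\big)\ge v'.
\]
\end{claim}

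\begin{proof}[Proof of Claim \ref{claim:avr}]
Fix $t$. For each $k\in\mathbb N$ choose $i=i(k)\ge k$ so large that $k^2\delta_i\le t$, $k^2t_i\le1$, and the volumes of $B_{\hat g_i(t)}(x_i,k)$ and $B_{g_\infty(t)}(x_\infty,k)$ differ by at most $1$. Put
\[
h_k=k^{-2}\hat g_i(t),\qquad h_k'=k^{-2}\hat g_i(0).
\]
By \eqref{eq:rescaled} both metrics have $\sec\ge-1$. By \eqref{eq:shrink} and \eqref{eq:rescaled},
\[
d_{h_k'}-K/k\le d_{h_k}\le e^{\delta_i/2}d_{h_k'}.
\]
Thus, along a subsequence, $(N_i,h_k,x_i)$ and $(N_i,h_k',x_i)$ have the same pointed Gromov-Hausdorff limit $(Y,y)$. Under a lower sectional curvature bound, the Hausdorff measure $\mathcal H^4$ is continuous with respect to such convergence \cite[Theorem 10.8]{BGP}. Using \eqref{eq:initialvol}, we conclude that
\[
\lim_k\Vol_{h_k}(B_{h_k}(x_i,1))=\mathcal H^4(B_Y(y,1))=\lim_k\Vol_{h_k'}(B_{h_k'}(x_i,1))\ge v'.
\]
The left side is the limit in the claim.
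\end{proof}

By Claim \ref{claim:avr} and volume comparison, every $g_\infty(t)$-ball of radius $r$ has volume at least $v'r^4$. In particular the unit ball about $x_\infty$ at time $1$ has volume at least $2/\alpha$, and Lemma \ref{lma:perelman} gives $|\Rm(g_\infty(1))|\le\alpha/2$. This contradicts the equality at $(x_i,t_i)$ for large $i$.
\end{proof}

\section{Approximation by closed manifolds and the main theorem}

In this section we pass from closed manifolds to open ones. The approximating manifolds have to satisfy the hypotheses of Theorem \ref{thm:closed} at every point, including the points near the seam of the double.

\begin{prop}\label{prop:approx}
Let $(M^4,g)$ be complete and non-compact, with $\sec\ge0$ and with all unit balls of volume at least $v$. Let $\omega$ be a smooth four-form with $\Rm+\omega\ge-1/2$ and $\|\omega\|_{L^2}\le\e/2$. Then there are closed manifolds $(N_i,g_i)$ with smooth four-forms $\omega_i$, and an exhaustion of $M$ by open sets $U_i$ embedded in $N_i$, such that
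\begin{enumerate}
\item[(1)] $g_i|_{U_i}\to g$ in $C^\infty_{loc}(M)$;
\item[(2)] $\Rm(g_i)+\omega_i\ge-1$ and $\|\omega_i\|_{L^2(g_i)}\le\e$;
\item[(3)] $\Vol_{g_i}(B_{g_i}(y,1))\ge10^{-3}v$ for all $y\in N_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $o\in M$ and let
\[
b(x)=\sup_\gamma\lim_{r\to\infty}\big(r-d(x,\gamma(r))\big),
\]
where $\gamma$ runs over the rays from $o$. This function is $1$-Lipschitz and convex \cite{CG}, and $b(o)=0$. If $x$ is far from $o$, then by compactness a minimal geodesic from $o$ to $x$ makes a small angle $\vartheta$ with some ray. Toponogov's theorem gives $b(x)\ge d(o,x)\cos\vartheta$. Hence $b\ge0.9\,d(o,\cdot)$ outside a compact set.

Let $i$ be large, and let $Z=\{b\le i+1\}$, which is compact. For $x\in Z$ with $b(x)\ge i-1$, let $\sigma_x$ be any unit speed minimal geodesic from $x$ to $o$. By convexity it stays in $Z$, and
\begin{equation}\label{eq:descent}
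b(\sigma_x(r))\le b(x)-0.9\,r\qquad\text{for }0\le r\le1.
\end{equation}
By the smoothing theorem of Greene-Wu \cite[Section 2]{GW}, for every $\eta\in(0,10^{-2}]$ there is a smooth function $u_\eta$ near $Z$ with
\[
|u_\eta-b|\le\eta,\qquad|\nabla u_\eta|\le1+\eta,\qquad\nabla^2u_\eta\ge-\eta g\qquad\text{on }Z.
\]
Taylor's formula on $\sigma_x|_{[0,1]}$ and \eqref{eq:descent} show that
\begin{equation}\label{eq:radial}
\langle\nabla u_\eta,-\sigma_x'(0)\rangle\ge0.9-\tfrac52\eta\ge0.8\qquad\text{if }i-1\le b(x)\le i+1.
\end{equation}
Therefore $\Omega_\eta=\{x\in Z:u_\eta(x)\le i\}$ is a smooth compact domain with
\[
\{b\le i-\eta\}\subset\Omega_\eta\subset\{b\le i+\eta\}.
\]
By \eqref{eq:radial}, a minimal geodesic from a point of $\Omega_\eta$ to $o$ cannot leave $\Omega_\eta$. In particular $\Omega_\eta$ is connected. The second fundamental form $A$ of $\partial\Omega_\eta$, with respect to the outer normal $\nu=\nabla u_\eta/|\nabla u_\eta|$, satisfies $A\ge-2\eta g$.

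We now make the boundary strictly convex by a small conformal change. Let $\phi=u_{1/100}$. On $\partial\Omega_\eta$, both $\nabla\phi$ and $\nabla u_\eta$ satisfy \eqref{eq:radial} and have length at most $1.01$. Hence
\[
\langle\nabla\phi,\nu\rangle\ge\frac{0.64-(1.01^2-0.64)}{1.01}>\frac14.
\]
Choose $\theta>0$ so small that $h=e^{2\theta\phi}g$ satisfies, on $Z$,
\begin{equation}\label{eq:h}
|\theta\phi|\le10^{-3},\quad\|h-g\|_{C^i(g)}\le1/i,\quad\Rm(h)+\omega\ge-1,\quad\int_Z|\omega|_h^2\,\dvol_h\le\e^2/2.
\end{equation}
Then choose $\eta<\theta/8$ and put $\Omega=\Omega_\eta$. The second fundamental form of $\partial\Omega$ with respect to $h$ is $e^{\theta\phi}(A+\theta\langle\nabla\phi,\nu\rangle g)$, which is positive definite.

Let $\pi:(N_i,g_i)\to(\Omega,h)$ be the double from Lemma \ref{lma:double}. We take $\kappa\le10^{-2}$ so small that the inner parallel set $\Omega^\kappa$ contains $\{b\le i-0.1\}$. Let $U_i=\{b<i-1\}$, regarded as a subset of one copy of $\Omega^\kappa$. Then (1) follows from \eqref{eq:h}.

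Let $\omega_i=\pi^*\omega$. For a bivector $\xi$ on $N_i$, Lemma \ref{lma:double}(2) and \eqref{eq:h} give
\[
\langle(\Rm(g_i)+\omega_i)\xi,\xi\rangle\ge\langle(\Rm(h)+\omega)\pi_*\xi,\pi_*\xi\rangle\ge-|\pi_*\xi|^2\ge-|\xi|^2.
\]
Let $J\le1$ be the absolute value of the Jacobian of $\pi$. Then $|\omega_i|=J\,|\omega|_h\circ\pi$, so
\[
\int_{N_i}|\omega_i|^2\,\dvol_{g_i}\le\int_{N_i}(|\omega|_h^2\circ\pi)\,J\,\dvol_{g_i}=2\int_\Omega|\omega|_h^2\,\dvol_h\le\e^2.
\]
This proves (2).

Finally, let $y\in N_i$. It lies within distance $2\kappa$ of a point $x$ in one of the two copies of $\Omega^\kappa$. Put $x'=x$ if $b(x)<i-1$, and $x'=\sigma_x(1/2)$ otherwise. By \eqref{eq:descent}, $b(x')\le i-0.44$, so $B_g(x',1/4)\subset\Omega^\kappa$. Applying the retraction in Lemma \ref{lma:double}(3) to $\sigma_x$, we can join $x$ to $x'$ inside $\Omega^\kappa$ by a curve of $h$-length at most $0.51$. Hence $B_{g_i}(y,1)$ contains a copy of $B_g(x',1/4)$. By volume comparison for $g$ and \eqref{eq:h}, this set has $h$-volume at least $\frac12\cdot4^{-4}v$. This proves (3).
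\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha$ and $\e$ be the constants of Theorem \ref{thm:closed} for $10^{-3}v$ and $\delta$. Apply Proposition \ref{prop:form} with $\e/2$ to obtain $\Lambda$ and $\omega$, and replace $(g_0,\omega)$ by $(2\Lambda g_0,2\Lambda\omega)$. By volume comparison, unit balls still have volume at least $v$. The conclusions (i)--(iii) are invariant under parabolic rescaling. So we may assume that $(M,g_0)$ satisfies the hypotheses of Proposition \ref{prop:approx}.

Let $(N_i,g_i)$ be the resulting closed manifolds. By Theorem \ref{thm:closed}, their Ricci flows $g_i(t)$ exist on $[0,T]$ with $T=\e^2$. They satisfy \eqref{eq:bounds}, (ii) and (iii), with functions $m_i$.

On each compact subset of $M$, the initial metrics converge smoothly to $g_0$. Together with $|\Rm|\le\alpha/t$, this gives curvature bounds there that are uniform in $i$ and in $t\in[0,T]$, by \cite[Corollary 3.2]{Chen}. The modified Shi estimates \cite[Theorem 14.16]{Chow} then bound all derivatives of the curvature up to $t=0$. So a subsequence of $g_i(t)$ converges in $C^\infty_{loc}(M\times[0,T])$ to a Ricci flow $g(t)$ with $g(0)=g_0$.

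Passing to the limit in \eqref{eq:shrink} gives $d_{g(t)}\ge d_{g_0}-K\sqrt t$, so $g(t)$ is complete. The estimate \eqref{eq:shrink} also confines each ball $B_{g_i(t)}(x,\sqrt t)$ to a fixed compact subset of $M$. Hence \eqref{eq:bounds} passes to the limit, and (i) follows from \cite{CGT} after increasing $\alpha$ in terms of $v$. Assertion (ii) passes to the limit directly. Assertion (iii) holds with $m=\liminf_im_i$, by Fatou's lemma.
\end{proof}

\section{Souls of positive dimension}

We now deduce Theorem \ref{thm:soul}. Let $S$ be a soul of a complete open manifold $X$ with $\sec\ge0$, and let $P:X\to S$ be a distance non-increasing retraction. Perelman \cite{PerSoul} proved the following.
\begin{enumerate}
\item[(P1)] $P$ is a $C^1$ Riemannian submersion, and $P(\exp_q\xi)=q$ for every normal vector $\xi$ at $q\in S$.
\item[(P2)] If $\xi(s)$ is a parallel normal field along a geodesic $\gamma(s)$ in $S$, then $s\mapsto\exp_{\gamma(s)}\xi(s)$ is a horizontal geodesic over $\gamma$.
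\end{enumerate}
We also use the theorem of Strake \cite{Strake} and Yim \cite{Yim}: if the normal holonomy of $S$ is trivial, then $X$ is isometric to a product $S\times F$.

\begin{lma}\label{lma:soul}
If $X$ is four-dimensional, $S$ is a two-sphere and its normal holonomy is non-trivial, then $X$ is non-collapsed.
\end{lma}

\begin{proof}
We first recall why the normal exponential map is a diffeomorphism, a fact due to Walschap \cite{Walschap}. Call a unit normal vector $\xi$ a ray direction if $d(\exp(r\xi),S)=r$ for all $r>0$. The set of ray directions is closed and non-empty. Suppose that $\exp(r\xi)=\exp(r'\xi')$. By (P1), $\xi$ and $\xi'$ have the same foot point. By (P2) and the uniqueness of horizontal geodesics, the equality persists under parallel transport along broken geodesics in $S$. So the set of ray directions is invariant under parallel transport. The holonomy group is connected and non-trivial, hence equal to $SO(2)$. Thus every unit normal vector is a ray direction, and the normal exponential map is a diffeomorphism.

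It follows that $P$ is smooth, and that each fiber $F_q$ is a plane with induced metric $dr^2+f(r,\vartheta)^2d\vartheta^2$, where $r=d(\cdot,S)$. The shape operator $\mathcal A$ of the level sets of $r$ satisfies $\mathcal A'+\mathcal A^2\le0$ for all $r\in(0,\infty)$. A negative eigenvalue would blow up in finite time, so $\mathcal A\ge0$. Hence $f$ is non-decreasing in $r$. By compactness of $S$ there is $c\in(0,1/4]$ such that every circle $F_q\cap\{r=r_1\}$ with $r_1\ge1/8$ has length at least $c$.

Let $y\in F_q$. For each $r_1\in[r(y)+1/8,r(y)+1/4]$, an arc of length $c$ of this circle lies within distance $1/2$ of $y$. So $F_q\cap\bar B(y,1/2)$ has area at least $c/8$. Now let $x\in X$. For each $q\in B_S(P(x),1/2)$, a horizontal lift of a minimal geodesic gives a point $y\in F_q$ with $d(x,y)<1/2$. The coarea formula for $P$ yields
\[
\Vol(B(x,1))\ge\frac c8\,\inf_{p\in S}\mathrm{Area}\big(B_S(p,1/2)\big)>0.\qedhere
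\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:soul}]
By the soul theorem \cite{CG}, the soul of $M$ has positive dimension. Let $X$ be the universal cover of $M$. Suppose first that $X$ splits isometrically as a product of two factors of positive dimension. Each factor has dimension at most three and $\sec\ge0$, so $\Rm(g_0)\ge0$. In this case the flow exists by \cite[Theorem 1]{CRW}.

Suppose that $X$ does not split. Then $\pi_1(M)$ is finite \cite{CG}, and a soul $S$ of $X$ is a closed simply connected manifold of the same dimension as the soul of $M$. This dimension is therefore two or three. The normal holonomy of $S$ is non-trivial, which rules out codimension one. So $S$ is a two-sphere, and $X$ is non-collapsed by Lemma \ref{lma:soul}. The finite quotient $M$ is non-collapsed as well, and Theorem \ref{thm:main} applies.
\end{proof}

\appendix

\section{Doubling a strictly convex domain}

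\begin{lma}\label{lma:double}
Let $(\Omega,h)$ be a compact Riemannian manifold whose boundary has positive definite second fundamental form. Let $\rho=d_h(\cdot,\partial\Omega)$ and $\Omega^\kappa=\{\rho\ge\kappa\}$. For all small $\kappa>0$ there are a closed Riemannian manifold $(N,g_N)$ and a smooth $1$-Lipschitz map $\pi:N\to\Omega$, two-to-one over the interior of $\Omega$, with the following properties.
\begin{enumerate}
\item[(1)] $\pi^{-1}(\Omega^\kappa)$ consists of two isometric copies of $\Omega^\kappa$, and every point of $N$ is within distance $2\kappa$ of one of them.
\item[(2)] $\langle\Rm(g_N)\xi,\xi\rangle\ge\langle\Rm(h)\pi_*\xi,\pi_*\xi\rangle$ for all $\xi\in\Lambda^2TN$.
\item[(3)] There is a retraction $\Omega\to\Omega^\kappa$ that does not increase the length of curves.
\end{enumerate}
\end{lma}

\begin{proof}
For small $\kappa$, the function $\rho$ is smooth on the collar $\{\rho\le2\kappa\}$, and its level sets there have positive definite second fundamental form $A_\rho$. Their metrics decrease as $\rho$ increases. So pushing $\{\rho\le\kappa\}$ onto $\{\rho=\kappa\}$ along normal geodesics proves (3).

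Fix a concave non-decreasing function $f$ on $[0,\infty)$, smooth on $(0,\infty)$, with $f(r)=2\sqrt r$ near $0$ and $f=1$ on $[1,\infty)$. Define
\[
N=\big\{(x,z)\in\Omega\times\R:\ |z|=\kappa f(\rho(x)/\kappa)\big\},
\]
with the metric induced by $h+dz^2$, and let $\pi(x,z)=x$. In collar coordinates, $N$ is the product of $\partial\Omega$ with a smooth convex curve in the $(\rho,z)$-plane. Over $\Omega^\kappa$ it is $\Omega^\kappa\times\{\pm\kappa\}$. So $N$ is a smooth closed hypersurface, and (1) holds.

Let $\nu$ be the outer unit normal of $N$, so that $\langle\nu,\partial_\rho\rangle\le0$ on the collar. There the second fundamental form $A$ of $N$ is the direct sum of the curvature of the plane curve and of $-\langle\nu,\partial_\rho\rangle A_\rho$. Over $\Omega^\kappa$ it vanishes. Hence $A\ge0$, and the induced operator $A\wedge A$ on $\Lambda^2TN$ is non-negative. Assertion (2) now follows from the Gauss equation.
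\end{proof}

\section{Metrics with isotropic curvature unbounded from below}\label{app:example}

Let $\mathcal R$ be the algebraic curvature operator with blocks $A=\mathrm{diag}(4,-\frac12,-\frac12)$, $B=0$ and $C=1$. Its sectional curvatures are at least $\frac12(-\frac12+1)>0$. The two lowest eigenvalues of $A$ have negative sum, so $\mathcal R$ has a negative isotropic curvature.

Let $g$ be the metric on one sheet of the hyperboloid $x_5^2=1+x_1^2+\dots+x_4^2$ in Euclidean $\R^5$. It has $\sec>0$ and Euclidean volume growth. Choose distinct points $p_j\to\infty$. In normal coordinates at $p_j$, interpolate linearly between $g$ and a metric with the same $1$-jet at $p_j$ and with curvature $j\mathcal R$ there. Near $p_j$, all of these metrics $g'$ satisfy the open conditions
\[
\sec(g')>0,\qquad \tfrac12g<g'<2g.
\]
By the local flexibility theorem of B\"ar-Hanke \cite{BH}, we can modify $g$ in disjoint small neighborhoods of the $p_j$ so that these conditions hold everywhere and the curvature at $p_j$ equals $j\mathcal R$. The new metric is complete and non-collapsed, so Theorem \ref{thm:main} applies to it. Its isotropic curvature is unbounded from below, and hence so are its $1$-isotropic curvature, its complex sectional curvature and its curvature operator.

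\end{document}
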